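\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\diag}{diag}
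\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[DIFFERENTIAL RIGIDITY OF ACCESSIBLE ACTIONS]{DIFFERENTIAL RIGIDITY OF ACCESSIBLE PARTIALLY HYPERBOLIC ACTIONS UNDER $C^1$-SMALL PERTURBATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider actions of $\ZZ^k\times\RR^\ell$ by translations on compact quotients of connected Lie groups. If such an action is accessible and has no rank one factor, then every $C^\infty$ action $C^1$-close to it is $C^\infty$ conjugate to a nearby translation action. No genericity is assumed, and Jordan blocks, simple factors of rank one and nilpotent radicals are allowed. In particular the result covers every higher rank partially hyperbolic translation action on a compact quotient of a simple Lie group. The proof replaces the computation of generating relations by a study of the holonomy group of the perturbed action.
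\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group with Lie algebra $\fg$, let $\Gamma$ be a cocompact lattice, and put $X=G/\Gamma$. A continuous homomorphism $i_0$ from $A=\ZZ^k\times\RR^\ell$ to $G$ defines a \emph{translation action} $\alpha_0(a)x=i_0(a)x$. There is a finite set $\Phi$ of nonzero linear functionals on $\RR^{k+\ell}$ and a decomposition into weight spaces
$$\fg=\fg_0\oplus\bigoplus_{\lambda\in\Phi}\fg_\lambda,\qquad [\fg_\lambda,\fg_\mu]\subseteq\fg_{\lambda+\mu},$$
such that the eigenvalues of $\Ad i_0(a)$ on $\fg_\lambda$ have modulus $e^{\lambda(a)}$. Let $Z$ and $U_\chi$, $\chi\in\Phi$, be the connected subgroups with Lie algebras $\fg_0$ and $\fu_\chi=\bigoplus_{s>0}\fg_{s\chi}$. Their orbits form the neutral foliation and the coarse Lyapunov foliations. The action is \emph{accessible} if the groups $U_\chi$ generate $G$. It has a \emph{rank one factor} if there is a connected normal Lie subgroup $N\neq G$, with Lie algebra $\mathfrak n$, such that $N\Gamma$ is closed and the weights of $\fg/\mathfrak n$ span a space of dimension at most one.

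Local rigidity of the standard higher rank Anosov actions is due to Katok and Spatzier \cite{KS97}. For partially hyperbolic actions, Damjanovi\'c and Katok \cite{DK,D} developed a geometric method which reads cycles of Lyapunov foliations as relations in $G$, and applied it to generic restrictions of Cartan actions. By computing further relations, Z.~J.~Wang \cite{W09} treated $C^2$-small perturbations of generic restrictions for $Sp(2n,\RR)$, and of a non-generic family for $SL(2n,\RR)$ and $SL(2n,\CC)$. Vinhage \cite{V15} extended the method to generic restrictions in general higher rank simple groups and to $C^1$-small perturbations.

The most general result we know for $C^1$-small perturbations is that of Vinhage and Wang \cite[Theorem 3.1]{VW}. It concerns semisimple groups and their semidirect products with $\RR^N$, and requires the weights of \emph{each simple factor} to span at least a plane. It gives a H\"older conjugacy, which is shown to be smooth only if no root, and no weight of $\RR^N$, vanishes on $A$. Representations having both a zero weight and an invariant skew form are excluded. For simple factors on which the action has rank one, Vinhage \cite{V19} proved cocycle rigidity of the unperturbed action. By a KAM scheme, Z.~J.~Wang \cite{WKAM} obtained smooth conjugacies for symmetric space examples and many twisted ones, accessible or not. There the perturbation must be small in $C^{\ell_0}$, for some $\ell_0$ depending on the action.

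\begin{example}\label{ex:1}
For the group $\{\diag(e^s,e^s,e^t,e^{-2s-t})\}$ acting on a compact quotient of $SL(4,\RR)$, these results give only a H\"older conjugacy for a $C^1$-small perturbation. For the plane $t_1+t_2+t_3=0$ in the diagonal group of $SL(2,\RR)^3$, acting on an irreducible compact quotient, they give no conjugacy for such a perturbation.
\end{example}

In this paper we obtain a smooth conjugacy from $C^1$-closeness for all accessible translation actions without rank one factors. As noted in \cite{W09}, accessibility is necessary for the geometric method to apply.

\subsection{The main results}
Closeness of actions is always measured on a compact generating set of $A$.

\begin{theorem}\label{th:main}
Let $\alpha_0$ be an accessible translation action on $X=G/\Gamma$ without rank one factors. For every $C^\infty$ action $\alpha$ of $A$ sufficiently $C^1$-close to $\alpha_0$ there are a $C^\infty$ diffeomorphism $\psi$ of $X$, $C^0$-close to the identity, and a homomorphism $i:A\to G$ close to $i_0$, with $i(a)\in Zi_0(a)$, such that
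$$\alpha(a)\psi(x)=\psi(i(a)x)\qquad\text{for all }a\in A,\ x\in X.$$
\end{theorem}

Suppose that $G$ is semisimple and $\Gamma$ is irreducible. Then the hypotheses say that every simple factor carries a nonzero weight and that $\Phi$ contains two linearly independent elements. This covers Example \ref{ex:1}. If $G$ is simple, only the second condition remains. Theorem \ref{th:main} contains the two rigidity theorems of \cite{W09}, and makes the conjugacy smooth in all cases of \cite[Theorem 3.1]{VW}. For accessible restrictions of Cartan actions it is sharp.

\begin{corollary}\label{cor:iff}
Let $G$ be semisimple and let $\alpha_0$ be accessible, with $i_0(A)$ contained in a connected split Cartan subgroup. The conclusion of Theorem \ref{th:main} holds if and only if $\alpha_0$ has no rank one factor.
\end{corollary}

\begin{remark}
We do not know whether accessibility can be removed from Theorem \ref{th:main}, for instance for the diagonal group of the first two factors on an irreducible quotient of $SL(2,\RR)^3$. Non-accessible actions and double coset spaces, both of which appear in \cite{WKAM}, are not treated here.
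\end{remark}

\subsection{Relations between holonomies}
Theorem \ref{th:main} rests on two statements about the perturbed action. We describe the objects here and construct them in Section \ref{sec:2}. Take $G$ simply connected. The neutral leaves of $\alpha$ in the universal cover are indexed by the cosets $Zg$. Let $M$ be the space of pairs $(x,g)$ with $x$ on the leaf indexed by $Zg$. The group $\Gamma$ acts on $M$ on the right, and $Z$ acts by translating $g$. The group $U_\chi$ acts by translating $g$ and sliding $x$ along a stable leaf of $\alpha$.

Let $\cH$ be the group of homeomorphisms of $M$ generated by $Z$ and all $U_\chi$, and let $\cP$ be the subgroup generated by the $U_\chi$. Let $\cR\subseteq\cH$ consist of the elements which do not move $g$; these come from words that are relations in $G$. Finally, let $\cN_\chi$ be generated by the groups $U_\lambda$ with $\lambda\notin\RR\chi$. The following hold under the hypotheses of Theorem \ref{th:main}.

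\begin{theorem}\label{th:closure}
For all $\chi\in\Phi$ and $q\in M$, the closure of $\cN_\chi q\Gamma$ is $\cP$-invariant.
\end{theorem}

\begin{theorem}\label{th:central}
Every element of $\cR$ commutes with every element of $\cP$.
\end{theorem}

We deduce Theorem \ref{th:main} from Theorem \ref{th:central} in Section \ref{sec:3}. Theorems \ref{th:closure} and \ref{th:central} are proved in Sections \ref{sec:4} and \ref{sec:5}.

Theorem \ref{th:central} takes the place of the central extension theorem of \cite{VW}. It cannot be derived from stable cycles alone, since in a factor $SL(2,\RR)$ these give no relation between the two unipotent subgroups. Theorem \ref{th:closure} supplies the missing information from the lattice, by comparing the exponential growth of $G$ with the slow drift along neutral leaves.

Several of the tools have been used before in related problems. Groups of Lyapunov paths are combined with the Gleason--Palais theorem in \cite{SV,DSVX}. Regularity is obtained from $C^1$-homogeneity in \cite{Wi}, and global holonomies between neutral leaves appear in \cite{ZWW}. Section \ref{sec:lattice} adapts the stability argument of Thurston \cite{T}. The use of holonomies that preserve normal forms to prove smoothness in the presence of Jordan blocks comes from \cite{FKS}; see also \cite{KS25}.

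\subsection{Proof of Corollary \ref{cor:iff}}
Sufficiency is Theorem \ref{th:main}. Suppose that $N$ defines a rank one factor, and let $\fg_1$ be the ideal complementary to $\mathfrak n$. Then $i_0(a)=n(a)\exp(\chi(a)Y)$, where $n:A\to N$ is a homomorphism, $\chi\ne0$, and $Y\in\fg_1$ is a nonzero split element.

On $X_1=G/N\Gamma$ the centralizer of a maximal split Cartan subgroup has a compact orbit \cite[\S8]{Mos}. Hence the flow of $Y$ has an invariant probability measure other than Haar measure, and so it has two distinct ergodic ones $\nu_1,\nu_2$. Choose a smooth function $\tau$ on $X_1$, arbitrarily $C^\infty$-close to $1$, with distinct means $m_j=\int\tau\,d\nu_j$. The flow $\varphi_t$ of $Y/\tau$ on $X$ commutes with $N$, so $\alpha(a)=n(a)\varphi_{\chi(a)}$ is an action close to $\alpha_0$.

Above a $\nu_j$-typical point, the Lyapunov exponents of $\alpha(a)$ are $\lambda(a)$ for the weights of $\mathfrak n$ and $\lambda(a)/m_j$ for the weights of $\fg_1$. A translation has the same exponents at all points. Thus $\alpha$ is not $C^1$ conjugate to a translation action. \qed

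\section{Accessible actions and their perturbations}\label{sec:2}

\subsection{Translation actions on $G/\Gamma$}\label{sec:alg}
From now on the hypotheses of Theorem \ref{th:main} are in force. We replace $G$ by its universal cover and $\Gamma$ by its preimage. For $a\in A$, a chosen lift of $i_0(a)$ is also denoted by $a$. Such lifts commute up to central elements of $\Gamma$. All Lie groups carry right-invariant Riemannian metrics.

For $t\in\RR^{k+\ell}$ let $U^s_t$ be the connected subgroup with Lie algebra $\bigoplus_{\lambda(t)<0}\fg_\lambda$, and put $U^u_t=U^s_{-t}$. The center of $\fg$ lies in $\fg_0$, so $\Ad$ maps $U^s_t$ isomorphically onto a unipotent group. Hence these subgroups are closed and intersect one another as their Lie algebras do. The group $Z$ is the identity component of the common fixed group of the automorphisms which multiply each $\fg_\lambda$ by $e^{\lambda(t)}$. It is therefore closed, and $Z\cap U^s_t=\{1\}$. If $\Phi$ contains no negative multiple of $\chi$, we put $U_{-\chi}=\{1\}$.

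We call $t$ \emph{regular} if no element of $\Phi$ vanishes at $t$, and \emph{generic in $\ker\chi$} if exactly the multiples of $\chi$ do. \emph{Weyl chambers} are the components of the set of regular elements. Let $N_\chi\subseteq G$ be generated by the $U_\lambda$ with $\lambda\notin\RR\chi$. It is normalized by $Z$ and $U_{\pm\chi}$. So it is a connected normal subgroup, and it is closed because $G$ is simply connected.

Since $\Ad G$ acts trivially on $\fg/[\fg,\fg]$, accessibility implies that $\fg$ is perfect. Its radical $\mathfrak r$ is then nilpotent and $\mathfrak r=[\fg,\mathfrak r]$. Every simple quotient of $\fg$ carries a nonzero weight, so it is noncompact. We use the following standard consequences \cite[Chapters V and VIII]{R}. The group $\Gamma$ meets the radical in a cocompact lattice, and projects to lattices in the semisimple quotient and in its adjoint group. This adjoint group is a direct product of \emph{blocks}, in each of which the image of $\Gamma$ is an irreducible lattice. By the Borel density theorem, $\Ad\Gamma$ is Zariski dense in $\Ad G$.

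Let $\widehat G$ be the simply connected group whose Lie algebra is the universal central extension of $\fg$. The kernel $\cC$ of $\widehat G\to G$ is connected and central. Let $\widehat\Gamma$ and $\widehat Z$ be the preimages of $\Gamma$ and $Z$.

\begin{lemma}\label{le:alg}
\begin{enumerate}
\item For every $t$ there is $Y_t\in\fg_0$ with $\ad Y_t=\lambda(t)$ on each $\fg_\lambda$.
\item The group $N_\chi\Gamma$ is dense in $G$. In particular, $N_\chi$ has nontrivial image in every block.
\item If $t$ is generic in $\ker\chi$, then $U^s_t$ acts ergodically on $X$.
\item Every continuous homomorphism $f:\widehat\Gamma\to\RR$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The perfect Lie algebra $\ad\fg$ is algebraic, so it contains the logarithm of the hyperbolic Jordan component of $\Ad a$ for $a\in A$. This logarithm preserves the weight spaces, hence equals $\ad Y_a$ for some $Y_a\in\fg_0$. Extend by linearity.

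(2) The Lie algebra of the closure of $N_\chi\Gamma$ is $\Ad\Gamma$-invariant, hence an ideal. So the closure is $N\Gamma$ with $N\supseteq N_\chi$ connected and normal. The weights of $\fg/\mathfrak n$ lie in $\RR\chi$, which forces $N=G$.

(3) Moore's theorem \cite[Theorem 1.1]{Moo} states that a vector of a unitary representation which is fixed by $\exp\RR Y$ is fixed by the connected subgroup corresponding to the smallest ideal modulo which $\Ad(\exp\RR Y)$ is bounded. Let $\mathfrak i$ be the sum of these ideals over all $Y$ in the Lie algebra of $U^s_t$. Each such $\ad Y$ is nilpotent, so $Y$ is central modulo $\mathfrak i$. Central elements have weight zero, hence $Y\in\mathfrak i$.

Thus $\ad Y_t$ has no negative eigenvalue on the perfect algebra $\fg/\mathfrak i$. Its trace there is zero, so it has no positive eigenvalue either. It follows that a $U^s_t$-invariant function in $L^2(X)$ is $N_\chi$-invariant. As $N_\chi$ is normal, (2) shows that the function is constant.

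(4) Choose a bounded Borel section $s:X\to\widehat G$. The formula
$$g\mapsto\int_X f\bigl(s(gx)^{-1}gs(x)\bigr)\,dx$$
defines a homomorphism $\widehat G\to\RR$, which is zero because $\widehat G$ is perfect. It agrees with $f$ on the elements of $\widehat\Gamma$ that are central in $\widehat G$. So $f$ descends to $\Gamma$. Its restriction to the lattice in the radical extends to an $\Ad\Gamma$-invariant functional on $\mathfrak r$, which vanishes on $[\fg,\mathfrak r]=\mathfrak r$. Repeating the integration in the semisimple quotient, we see that $f$ descends to the lattice in the adjoint group. By (1) and (2), every block has real rank at least two. This lattice therefore has finite abelianization by Margulis' normal subgroup theorem \cite{M}.
\end{proof}

\subsection{Preliminaries on transformation groups}
We use four known results.
\begin{itemize}
\item[(F1)] A closed subset of a $C^1$ manifold which is an orbit of a group of $C^1$ diffeomorphisms is an embedded $C^1$ submanifold \cite{RSS}.
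\item[(F2)] A continuous action of a Lie group by $C^r$ diffeomorphisms, $r=1$ or $\infty$, is jointly $C^r$ \cite[Chapter V]{MZ}.
\item[(F3)] Let $O$ be a neighborhood of the identity in a locally compact group. Then some open subgroup has a compact normal subgroup contained in $O$ such that the quotient is a connected Lie group \cite[Chapter IV]{MZ}.
\item[(F4)] Suppose that a path-connected topological group admits a continuous injection into a manifold. Take the path components of its open sets as a basis of a new topology. With this topology it is a connected Lie group \cite[\S7]{GP}.
\end{itemize}
In (F4), a continuous map from a locally path-connected space to the group remains continuous in the new topology.

\begin{lemma}\label{le:equiv}
Let a group act by $C^1$ diffeomorphisms on manifolds $F$ and $F'$, transitively on $F$. Then every continuous equivariant map $F\to F'$ is $C^1$ and has constant rank.
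\end{lemma}

\begin{proof}
The graph is a $C^1$ submanifold by (F1). Both of its projections have constant rank by homogeneity. The projection to $F$ is bijective, hence a diffeomorphism.
\end{proof}

\begin{lemma}\label{le:quot}
Let a group act transitively by $C^2$ diffeomorphisms on a manifold $F$. Suppose that whenever $q_n\to q$ there are group elements $r_n$ with $r_nq=q_n$ and $r_n^{\pm1}\to\mathrm{id}$ in $C^1$ on compact sets. Let $\beta:F\to Q$ be a continuous open map onto a Hausdorff space, whose fibers are permuted by the group. Then $Q$ has a unique $C^1$ structure for which $\beta$ is a submersion.
\end{lemma}

\begin{proof}
The fibers are embedded $C^1$ submanifolds by (F1). Their tangent spaces form an invariant distribution, which is continuous by the hypothesis on $r_n$. It is $C^1$ by Lemma \ref{le:equiv}, applied to a section of the Grassmann bundle. So the components of the fibers are the leaves of a $C^1$ foliation.

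Suppose that $q_n,q_n'\to q$ and $\beta(q_n)=\beta(q_n')$. Then $r_n^{-1}q_n'$ tends to $q$ inside the embedded fiber of $q$, and is joined to $q$ by a short path in that fiber. Applying $r_n$, we see that $q_n$ and $q_n'$ lie in one plaque for large $n$. Thus $\beta$ is injective on small transversals, and these serve as charts.
\end{proof}

\subsection{Neutral and stable foliations}
For each $\chi\in\Phi$ fix $t$ generic in $\ker\chi$ and put $V_\chi=U^s_t$. Choose regular elements $a_\chi,a_\chi'\in A$ on the two sides of $\ker\chi$, with directions so close to that of $t$ that
\begin{equation}\label{eq:choice}
U^s_{a_\chi}=V_\chi U_\chi,\qquad U^s_{a'_\chi}=V_\chi U_{-\chi},\qquad \lambda(a_\chi)<\mu(a_\chi)
\end{equation}
for all weights $\lambda$ of $V_\chi$ and $\mu$ of $U_\chi$. Let $\cA\subset A$ be a finite symmetric set of regular elements which contains these and meets every Weyl chamber. We may assume that $\cA$ lies in our compact generating set. For $b$ in that generating set, let $f_b:G\to G$ be the lift of $\alpha(b)$ close to the translation by $b$. For $a\in\cA$, let $W^s_a$ be the strong stable foliation of $f_a$.

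Below, $\varepsilon>0$ is a small number fixed in terms of $\alpha_0$ and $\cA$, and $\alpha$ is as close to $\alpha_0$ as this choice requires. Positive constants $c,c_1,\theta$ depend only on $\alpha_0$ and $\cA$. Constants $C$ may also depend on $\varepsilon$ and $\alpha$.

For $a\in\cA$, an \emph{$a$-chain} is a sequence in $G$ with $g_{n+1}=w_nag_n$, where the $w_n$ lie in a fixed small neighborhood of $1$ in $Z$. Then $g_n=b_ng_0$ with $b_n\in Za^n$. If the neighborhood is small enough, then
\begin{equation}\label{eq:Ad}
\norm{(\Ad b_n|_{\fg_\lambda})^{\pm1}}\le Ce^{\pm n\lambda(a)+\varepsilon\abs n},\qquad \lambda\in\Phi\cup\{0\}.
\end{equation}

\begin{lemma}\label{le:chain}
If two $a$-chains $g_n,g_n'$ stay sufficiently close for all $n\ge0$, then $g_0'=zug_0$ with small $z\in Z$ and $u\in U^s_a$. If they do so for all $n\in\ZZ$, then $u=1$.
\end{lemma}

\begin{proof}
Write $g_0'g_0^{-1}=vzu$ with small factors in $U^u_a$, $Z$ and $U^s_a$. By induction, the corresponding small factors of $g_n'g_n^{-1}$ are $b_n'vb_n'^{-1}$, $b_n'zb_n^{-1}$ and $b_nub_n^{-1}$. Now use \eqref{eq:Ad}.
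\end{proof}

The next statement is standard; compare \cite{DK,VW}.

\begin{proposition}\label{pr:hps}
There is a $\Gamma$-equivariant homeomorphism $h$ of $G$, uniformly close to the identity, such that the sets $W^c(g)=h(Zg)$ form a foliation with uniformly $C^3$ leaves, and $f_bW^c(g)=W^c(bg)$. Each $f_a$, $a\in\cA$, is normally hyperbolic to this foliation, and
\begin{equation}\label{eq:slow}
\norm{Df_a^n|_{TW^c}}\le Ce^{\varepsilon\abs n}.
\end{equation}
\end{proposition}

\begin{proof}
For one element $a\in\cA$ this is the stability theorem for smooth normally hyperbolic foliations \cite[Theorems 6.1, 7.1, 7.2]{HPS}. The map $h^{-1}$ takes $f_a$-orbits to $a$-chains. Let $x=h(g)$ and consider the sequences $h^{-1}(f_a^nf_bx)$ and $b\,h^{-1}(f_a^nx)$. After the second is corrected by central elements of $\Gamma$, they are $a$-chains which stay close, because $\alpha(a)$ and $\alpha(b)$ commute. Lemma \ref{le:chain} gives $f_bx\in W^c(bg)$. Thus $TW^c$ is invariant under all the maps $f_b$. Being close to $\fg_0$, it is the center bundle of every element of $\cA$.
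\end{proof}

Define
$$M=\{(x,g)\in G\times G:x\in W^c(g)\},\qquad \pr(x,g)=x.$$
We call $F_g=W^c(g)\times\{g\}$ a \emph{fiber}, and give it the smooth structure and metric of $W^c(g)$. The coordinates $[z,g]=(h(zg),g)$ identify $M$ with $Z\times G$ as a topological manifold. Put
$$(x,g)\gamma=(x\gamma,g\gamma),\qquad z(x,g)=(x,zg),\qquad \hat b(x,g)=(f_bx,bg).$$
In coordinates, $z[z',g]=[z'z^{-1},zg]$. The set $\Delta=\{[1,g]:g\in G\}$ is compact modulo $\Gamma$ and meets each $Z$-orbit once.

Given $q\in\Delta$ and $a\in\cA$, define
\begin{equation}\label{eq:Psi}
\Psi_n=z_n\hat a^n,\qquad b_n=z_na^n,
\end{equation}
where $z_n\in Z$ is determined by $\Psi_nq\in\Delta$. Then $b_n$ satisfies \eqref{eq:Ad}. The homeomorphism $\Psi_n$ commutes with $\Gamma$ and maps $F_g$ to $F_{b_ng}$ by $f_a^n$, so its derivative along fibers is controlled by \eqref{eq:slow}.

\begin{proposition}\label{pr:action}
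Let $a\in\cA$. For $(x,g)\in M$ and $u\in U^s_a$, the leaves $W^s_a(x)$ and $W^c(ug)$ meet in a single point $y$, and $u\mapsto y$ is a homeomorphism onto $W^s_a(x)$. The formula $u(x,g)=(y,ug)$ defines a continuous action of $U^s_a$ which commutes with $\Gamma$ and has the following properties.
\begin{enumerate}
\item Conjugation by $z\in Z$ and by $\hat b$ takes the action of $u$ to that of $zuz^{-1}$ and $bub^{-1}$, respectively.
\item The actions of $U^s_a$ and $U^s_{a'}$, $a'\in\cA$, agree on $U^s_a\cap U^s_{a'}$.
\item The map $u:F_g\to F_{ug}$ is a $C^2$ diffeomorphism, and its derivative is continuous in $(u,x,g)$.
\item As $\alpha\to\alpha_0$ in $C^1$, the action converges to $u[z,g]=[z,ug]$, uniformly for bounded $u,z$ and all $g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $q=(x,g)\in\Delta$. By Lemma \ref{le:chain}, each $y$ in a local stable disc at $x$ lies in $W^c(\tau_q(y)g)$ for a small element $\tau_q(y)\in U^s_a$. This element is unique since $Z\cap U^s_a=\{1\}$. The map $\tau_q$ is continuous. It is injective because a local stable disc meets a neutral plaque at most once, and so it is open by invariance of domain. The disc is $C^0$-close to a disc in $U^s_ag$, so the image of its boundary stays away from $1$. Hence the image of $\tau_q$ contains a ball independent of $q$ and $\alpha$.

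The formula $\tau_q(y)=b_n^{-1}\tau_{\Psi_nq}(f_a^ny)b_n$, with $n$ large, extends $\tau_q$ to a homeomorphism $W^s_a(x)\to U^s_a$. This proves the first assertion on $\Delta$, and so on $M=Z\Delta$. Uniqueness of $y$ gives the group law, the commutation with $\Gamma$, and (1). For small $u$ and points of $\Delta$, continuity and (4) follow from the continuous dependence of local stable discs on the point and on the map. The general case follows from (1) and the group law.

For (2), let $u$ act as an element of $U^s_a$. We first claim that
$$d(\pr(uq),\pr(q))\le C\,d(u,1)^\theta\qquad\text{for }q\in\Delta,\ d(u,1)\le1.$$
Indeed, $b_{-m}ub_{-m}^{-1}$ is bounded for $m=\lfloor c_1\abs{\log d(u,1)}\rfloor$. So the images of the two points under $f_a^{-m}$ are at bounded distance in a stable leaf, and $f_a^m$ contracts this distance to $Ce^{-cm}$.

Now let $u\in U^s_a\cap U^s_{a'}$, and form $\Psi_n$ and $b_n$ for $a'$. By (1), $\Psi_nuq=(b_nub_n^{-1})\Psi_nq$. Hence the $f_{a'}$-orbits of $\pr(uq)$ and $\pr(q)$ approach each other at the rate $e^{-\theta cn}$. For $\varepsilon<\theta c$ this is faster than any neutral rate, so the two points lie on one leaf of $W^s_{a'}$. This proves (2).

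Finally, $u:F_g\to F_{ug}$ is the stable holonomy inside the center-stable leaf $h(ZU^s_ag)$. For a $C^{r+1}$ normally hyperbolic diffeomorphism which is center $r$-bunched, such holonomies are $C^r$, with first derivatives depending continuously on the endpoints (\cite{HPS,PSW}; see the statement in \cite[Section 2]{WW}). By \eqref{eq:slow}, this applies with $r=2$.
\end{proof}

\subsection{Paths and cycles}
The groups $\cH$, $\cP$ and $\cN_\chi$ of the introduction are now defined. We regard $Z$ and the $U^s_a$ as subgroups of $\cH$, and let $\cP_\chi\subseteq\cH$ be generated by $U_\chi$ and $U_{-\chi}$. The action on the coordinate $g$ gives a homomorphism $\pi:\cH\to G$ with kernel $\cR$. The subgroup $\cP$ is normal, $\cH=Z\cP$, and $\pi(\cP)=G$.

The group $\cH$ acts on the bundle of vectors tangent to the fibers of $M$. This bundle is a topological manifold, and the compact-open topology for this action makes $\cH$ a metrizable topological group. The inclusions of $Z$ and $U^s_a$ are continuous. A \emph{bounded set of words} is a set of products of boundedly many letters taken from compact subsets of $Z$ and of the $U_\chi$. Thus $\cH$ is a countable union of compact bounded sets of words.

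\begin{lemma}\label{le:trans}
The group $\cH$ acts transitively on $M$, and its orbit maps are open. For $q\in M$, every compact subset of $M$ lies in $\cW q$ for some bounded set of words $\cW$.
\end{lemma}

\begin{proof}
In the limit action of Proposition \ref{pr:action}(4), the groups $Z$ and $U_\chi$ generate a Lie group $Z\times G$ which acts simply transitively. By Sard's theorem, the map sending a word of some fixed pattern to its product is a submersion at some point. So there is a continuous family of words $\sigma(s)$, indexed by a closed ball, such that in the limit action $s\mapsto\sigma(s)q$ is a homeomorphism onto a neighborhood of $q$ for every $q\in\Delta$. By Brouwer's theorem the image still contains a neighborhood of $q$ when $\alpha$ is close to $\alpha_0$. Hence all orbits are open. As $M$ is connected, there is only one.

Let $O$ be a neighborhood of $1$ in $\cH$, and let $O_1$ be a closed neighborhood with $O_1^{-1}O_1\subseteq O$. The group $\cH$ is covered by countably many compact sets, each contained in a left translate of $O_1$. By Baire's theorem $O_1q$ has an interior point, so $Oq$ is a neighborhood of $q$. Likewise $\cW q$ has an interior point for some bounded set of words $\cW$, and finitely many translates of $\cW q$ cover any compact set.
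\end{proof}

In particular, the action of $\cR$ on each fiber $F_g$ satisfies the hypotheses of Lemma \ref{le:quot}.

\begin{lemma}\label{le:comm}
The subgroup $\cN_\chi$ is normal in $\cH$ and commutes with $\cR\cap Z\cP_\chi$.
\end{lemma}

\begin{proof}
Let $t$ be generic in $\ker\chi$, so that $\cN_\chi$ is generated by $U^s_t$ and $U^u_t$. Each of the groups $U^s_tU_{\pm\chi}$ and $U^u_tU_{\pm\chi}$ equals $U^s_a$ for some $a\in\cA$. By Proposition \ref{pr:action}, every letter from $Z$ or $U_{\pm\chi}$ therefore acts on $U^s_t$ and $U^u_t$ by conjugation in $\cH$ exactly as it does in $G$. The same is then true of any word in these letters.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:3}
In this section we assume Theorem \ref{th:central}. Put $p=[1,1]\in M$.

\subsection{The group of paths is a Lie group}
Since $\pi(\cP)=G$, we have $\cH=\cR\cP$. By Theorem \ref{th:central}, the subgroup $\cR\cap\cP$ is central in the transitive group $\cH$. An element of $\cP$ which fixes a point lies in this subgroup, so it fixes every point. Thus $\cP$ acts freely. By (F4) it is a connected Lie group, and it is a central extension of $G$.

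The element $\exp Y_t\in Z$ acts on $\cP$ by conjugation in the same way as any element of $\cP$ with the same image in $G$, because the two differ by an element of $\cR$. So an inner automorphism of $\cP$ multiplies the subspace $\fg_\lambda$ of its Lie algebra by $e^{\lambda(t)}$, for each $\lambda\in\Phi$. These subspaces generate the Lie algebra, which is therefore perfect. We obtain a surjective homomorphism $\widehat G\to\cP$ over $G$, and write $g\circ q$ for the resulting action of $\widehat G$ on $M$.

This homomorphism takes the weight spaces of nonzero weight, which generate the Lie algebra of $\widehat G$, to the spaces $\fg_\lambda$. Hence Proposition \ref{pr:action}(4) applies: as $\alpha\to\alpha_0$, the action of $\widehat G$ converges, uniformly on compact sets, to left translation in the second coordinate of $[z,g]$.

For $y\in\widehat Z$ with image $z\in Z$, put $j(y)q=z(y^{-1}\circ q)$. Then $j(y)\in\cR$. Since $\cR$ commutes with $\cP$, the map $j:\widehat Z\to\cR$ is a homomorphism, and it is onto because $\cH=Z\cP$. So $\widehat Z$ acts transitively on $F_1$, and the stabilizer $S$ of $p$ has dimension $\dim\cC$. In the limit $j(y)p=[z^{-1},1]$, and the stabilizer is $\cC$.

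\subsection{Cycles representing elements of the lattice}\label{sec:lattice}
For $\gamma\in\widehat\Gamma$ with image $\bar\gamma\in\Gamma$, put $q*\gamma=(\gamma^{-1}\circ q)\bar\gamma$. This is a right action of $\widehat\Gamma$ on $F_1$ which commutes with $\cR$. In the limit it is trivial.

\begin{proposition}\label{pr:lattice}
If $\alpha$ is sufficiently close to $\alpha_0$, then $p*\gamma=p$ for all $\gamma\in\widehat\Gamma$.
\end{proposition}

\begin{proof}
Suppose that this fails for a sequence $\alpha_m\to\alpha_0$, with stabilizers $S_m$. Every limit of elements of $S_m$ lies in $\cC$. As the dimensions agree, the Lie algebras of $S_m$ converge to the Lie algebra $\mathfrak c$ of $\cC$.

Fix a complement $\mathfrak m$ of $\mathfrak c$ in the Lie algebra of $\widehat Z$, and a small $\delta>0$. For large $m$ there is no $\xi\in\mathfrak m$ with $0<\abs\xi\le\delta$ and $\exp\xi\in S_m$. Otherwise suitable integer multiples would accumulate at some $\xi\in\mathfrak m$ with $\delta/2\le\abs\xi\le\delta$ and $\exp\xi\in\cC$. It follows that $\xi\mapsto(\exp\xi)S_m$ is injective on a fixed ball in $\mathfrak m$. Moreover, for small $\xi,\xi'\in\mathfrak m$ and uniformly in $m$,
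$$\exp\xi\exp\xi'\in(\exp\xi'')S_m,\qquad \xi''=\xi+\xi'+O(\abs\xi\abs{\xi'})\in\mathfrak m.$$

The maps $\xi\mapsto j(\exp\xi)p$ converge to a local homeomorphism at $0$. By Brouwer's theorem we can write $p*\gamma=j(\exp\xi_m(\gamma))p$ for large $m$, where $\xi_m(\gamma)\in\mathfrak m$ tends to $0$ uniformly on compact subsets of $\widehat\Gamma$. Since $*$ commutes with $j$,
\begin{equation}\label{eq:add}
\xi_m(\gamma\gamma')=\xi_m(\gamma)+\xi_m(\gamma')+O(\abs{\xi_m(\gamma)}\abs{\xi_m(\gamma')}).
\end{equation}

Let $X_1,\dots,X_r$ be a basis of $\mathfrak c$. Let $\Sigma$ consist of the elements $\exp X_i$ and of lifts of finitely many generators of $\Gamma$. Let $\eta_m$ be the maximum of $\abs{\xi_m}$ on $\Sigma$, and let $\eta_m'$ be its supremum on the arcs $\exp([0,1]X_i)$. Apply \eqref{eq:add} to the square of a point of an arc. This square lies on the arc or on its translate by $\exp X_i$, so
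$$2\eta_m'\le\eta_m'+\eta_m+O(\eta_m'^2).$$
Hence $\eta_m'\le2\eta_m$ for large $m$. The set $\Sigma$ and the arcs generate $\widehat\Gamma$, so $\eta_m>0$ by our assumption.

By \eqref{eq:add}, the sequence $\xi_m(\gamma)/\eta_m$ is bounded for each $\gamma$, and its limit along a nonprincipal ultrafilter is a homomorphism $\widehat\Gamma\to\mathfrak m$. This homomorphism is nonzero on $\Sigma$. It is bounded near the identity, hence continuous. This contradicts Lemma \ref{le:alg}(4).
\end{proof}

\subsection{The topological conjugacy}
By Proposition \ref{pr:lattice} the group $\cC$ fixes $p$, so it acts trivially. Thus $\circ$ is an action of $G$, the homomorphism $j$ is defined on $Z$, and $\gamma\circ p=p\gamma$ for $\gamma\in\Gamma$. Put
$$\psi(g)=\pr(g\circ p).$$
This map is continuous, $\Gamma$-equivariant and uniformly close to the identity. It is onto because $Z\cP$ is transitive and $Z$ preserves $\pr$.

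If $\psi(g')=\psi(g)$, then $g'=zg$ with $z\in Z$, and $j(z)$ fixes $g'\circ p$. Hence $j(z)$ fixes the whole $\cP$-orbit of $p$, and $\psi(z^ng)=\psi(g)$ for all $n$. All powers of $z$ are then close to $1$, so $z=1$. Thus $\psi$ induces a homeomorphism of $X$.

For $b$ in the generating set, write $\hat bp=z(g_b\circ p)$ with $z\in Z$, so that $g_b=z^{-1}b$. By Proposition \ref{pr:action}(1), the map $z^{-1}\hat b$ conjugates the action of $g\in G$ to that of $g_bgg_b^{-1}$. Therefore $z^{-1}\hat b(g\circ p)=(g_bg)\circ p$, that is,
$$f_b\psi(g)=\psi(g_bg).$$
As $\psi$ is close to the identity, $g_b$ is close to $b$. So $\psi^{-1}\alpha\psi$ acts by translations close to those of $\alpha_0$. The original group acts on $X$ with a discrete central kernel, and a commutator in this kernel which is close to $1$ is trivial. Hence these translations come from a homomorphism $i$ as in Theorem \ref{th:main}.

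\subsection{Smoothness of the conjugacy}
Fix $\chi$, and write $a,a',V$ for $a_\chi,a'_\chi,V_\chi$. By Proposition \ref{pr:action}, the map $\psi$ takes $U^s_bg$ homeomorphically onto $W^s_b(x)$ for every $b\in\cA$, where $x=\psi(g)$. By \eqref{eq:choice},
\begin{equation}\label{eq:inter}
\psi(Vg)=W^s_a(x)\cap W^s_{a'}(x),\qquad \psi(U_\chi g)=W^s_a(x)\cap W^s_{-a'}(x).
\end{equation}
Also by \eqref{eq:choice}, the stable bundle $E^s$ of $\alpha(a)$ has a fast subbundle $E^{ss}$ close to the Lie algebra of $V$.

The spectrum of $D\alpha(a)$ on $E^s$ lies in narrow bands around the numbers $\lambda(a)$. The normal form theorem for contracting foliations \cite{KS16,K} then provides $C^\infty$ diffeomorphisms $H_x:W^s_a(x)\to E^s_x$ with the following properties. They satisfy $H_x(x)=0$ and $D_xH_x=\mathrm{id}$, and they depend continuously on $x\in X$ in the $C^\infty$ topology on compact sets. For $y\in W^s_a(x)$, the map $H_yH_x^{-1}$ is a sub-resonance polynomial composed with a translation.

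Sub-resonance polynomials have degree at most some fixed $d$, and their slow components do not depend on the fast variables. So $H_yH_x^{-1}$ induces a polynomial diffeomorphism
$$P_{x,y}:E^s_x/E^{ss}_x\to E^s_y/E^{ss}_y$$
of degree at most $d$. In particular, the preimages under $H_x$ of the cosets of $E^{ss}_x$ form a foliation of $W^s_a(x)$ tangent to $E^{ss}$.

The bundle $E^{ss}$ is preserved by $\alpha(a')$, which contracts it faster than any neutral rate. So each leaf of this foliation lies in a leaf of $W^s_{a'}$, and by \eqref{eq:inter} in a set $\psi(Vg)$. The leaf is open in that set by invariance of domain. Since $V$ is connected, the leaves are exactly the sets $\psi(Vg)$. Consequently
$$\Theta_g:U_\chi\to E^s_x/E^{ss}_x,\qquad \Theta_g(u)=H_x(\psi(ug))+E^{ss}_x,\qquad x=\psi(g),$$
is a homeomorphism. This map, and hence its inverse, depends continuously on $g\Gamma$ in the compact-open topology.

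For $v\in V$ we have $uvg\in Vug$, because $U_\chi$ normalizes $V$. Therefore $\Theta_{vg}=P_{x,\psi(vg)}\Theta_g$. The set of pairs $(g\Gamma,g'\Gamma)$ for which $\Theta_{g'}\Theta_g^{-1}$ is a polynomial of degree at most $d$ is closed. It contains the pairs $(g\Gamma,vg\Gamma)$, which are dense by Lemma \ref{le:alg}(3). So it is all of $X\times X$.

For $u_0\in U_\chi$ we have $\Theta_{u_0g}(u)=P_{x,\psi(u_0g)}\Theta_g(uu_0)$. It follows that $\Theta_g$ conjugates right translation by $u_0$ to a polynomial map. By (F2) the resulting simply transitive action of $U_\chi$ on $E^s_x/E^{ss}_x$ is smooth, so its orbit map $\Theta_g$ is a $C^\infty$ diffeomorphism. The polynomials $\Theta_{g'}\Theta_g^{-1}$ vary continuously with $g'$. Hence $\Theta_{g'}$ is continuous in $g'$ in the $C^\infty$ topology.

Thicken a local disc of $W^s_{-a'}(x)$ by applying the translations $\exp Y$ with small $Y\in\fg_0\oplus\fu_{-\chi}$. The result meets $W^s_a(x)$ transversally near $x$, in a $C^\infty$ disc $D_x$ whose tangent space is close to $\fu_\chi$. This disc depends continuously on $x$ in the $C^\infty$ topology. By \eqref{eq:inter} it contains $\psi(ug)$ for small $u\in U_\chi$. The map $D_x\to E^s_x/E^{ss}_x$ induced by $H_x$ is a local diffeomorphism at $x$, and it takes $\psi(ug)$ to $\Theta_g(u)$. So $\psi$ has derivatives of all orders along $U_\chi$, they are continuous on $X$, and the first derivative maps $\fu_\chi$ onto $T_xD_x$.

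A continuous function on $X$ with continuous derivatives of all orders along each of a family of homogeneous foliations, whose Lie algebras generate $\fg$, is $C^\infty$ \cite[Theorem 2.1]{KS94}. Hence $\psi$ is $C^\infty$.

Finally, $\psi(zg)=\pr(j(z^{-1})(g\circ p))$ for $z\in Z$. The orbit map $z\mapsto j(z)(g\circ p)$ is injective, so it is an immersion by Lemma \ref{le:equiv}. Thus $D\psi$ maps $\fg_0$ onto $TW^c$. The space $T_xW^c$ and the spaces $T_xD_x$ for the various $\chi$ are close to $\fg_0$ and the $\fu_\chi$, so they span $T_xX$. Therefore $D\psi$ is invertible and $\psi$ is a $C^\infty$ diffeomorphism. \qed

\section{Proof of Theorem \ref{th:closure}}\label{sec:4}

\subsection{Basic settings}
Fix $\chi$ and put $p=[1,1]$. Let $S_1\subseteq\cH$ be the stabilizer of $p$, and let $S_2=\{\sigma\in\cH:\sigma p\in p\Gamma\}$. Since $\cH$ commutes with $\Gamma$, the subgroup $S_1$ is normal in $S_2$, and $\pi$ identifies $S_2/S_1$ with $\Gamma$. For $i=1,2$ let $T_i$ be the closure of the subgroup $\cN_\chi S_i$, and put $B_i=\cH/T_i$.

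By Lemma \ref{le:trans} we have $M=\cH/S_1$ as a topological space. So there are continuous open maps $\beta_i:M\to B_i$, whose fibers through $q$ are the closures of $\cN_\chi q$ and of $\cN_\chi q\Gamma$, respectively. The spaces $B_i$ are Hausdorff, locally compact and second countable. We must show that $\cP$ acts trivially on $B_2$.

The subgroup $T_1$ is normal in $T_2$. The group $\overline\Gamma=T_2/T_1$ is a closed subset of $B_1$, hence locally compact. It acts on $B_1$ on the right, commuting with $\cH$, and the quotient is $B_2$. There is a natural homomorphism $\Gamma\to\overline\Gamma$, given by $\gamma\mapsto\beta_1(p\gamma)$. The map $\pi$ induces a map $B_1\to G/N_\chi$, and by restriction a continuous homomorphism
$$\kappa:\overline\Gamma\to G/N_\chi$$
which sends the image of $\gamma\in\Gamma$ to $\gamma N_\chi$.

\subsection{A counting argument}

\begin{lemma}\label{le:onto}
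The homomorphism $\kappa$ is onto, and hence open.
\end{lemma}

\begin{proof}
Suppose that $\kappa$ is not onto.

\emph{Step 1. There is a block $G_*$ such that every $\gamma\in\Gamma$ whose image in $\overline\Gamma$ is close to $1$ has trivial image in $G_*$.}

The Lie group $G/N_\chi$ has no small subgroups. By (F3), the restriction of $\kappa$ to some open subgroup factors through a connected Lie group. Its image is a connected Lie subgroup $J\neq G/N_\chi$, and every smaller open subgroup has the same image. So $J$ is normalized by $\Gamma$. By Lemma \ref{le:alg}(2), its Lie algebra is a proper ideal.

Since $\fg$ is perfect, $G/N_\chi$ has an adjoint simple quotient $G_1$ in which $J$ has trivial image. Let $G_*$ be the block that has $G_1$ as a factor. An irreducible lattice in $G_*$ projects injectively to $G_1$, and the claim follows.

Let $\Gamma_0$ be the kernel of $\Gamma\to G_*$. We use the product metric on $M=Z\times G$, which is $\Gamma$-invariant.

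\emph{Step 2. There is $\delta>0$ such that $\gamma\in\Gamma_0$ whenever $q\in\Delta$ and some point of $\cN_\chi q\gamma$ is $\delta$-close to $q$.}

Otherwise there are $q_n\in\Delta$, $\gamma_n\notin\Gamma_0$ and $q_n'\in\cN_\chi q_n\gamma_n$ with $d(q_n,q_n')\to0$. Translating both points by an element of $\Gamma$ replaces $\gamma_n$ by a conjugate. So we may assume that both sequences converge to one point $\sigma p$. By Lemma \ref{le:trans}, $q_n=\sigma\sigma_np$ and $q_n'=\sigma\sigma_n'p$ with $\sigma_n,\sigma_n'\to1$. Since $\cN_\chi$ is normal, $p\gamma_n\in\cN_\chi\sigma_n^{-1}\sigma_n'p$. Hence $\gamma_n\to1$ in $\overline\Gamma$, contrary to Step 1.

\emph{Step 3. Exponentially many points can be reached with small neutral drift.}

Let $G'$ be the image of $N_\chi$ in $G_*$. By Lemma \ref{le:alg}(2) it is a nontrivial direct factor of $G_*$, so it is a noncompact semisimple group. Let $\varpi:G\to G'$ be the projection. Fix, independently of $\alpha$, a bounded set $\cW$ of words in the groups $U_\lambda$, $\lambda\notin\RR\chi$, such that $\varpi\pi(\cW)$ contains the ball of radius $2$ about $1$. By Proposition \ref{pr:action}(4), for $[1,g]\in\Delta$ and $\varphi\in\cW$ there is $w\in Z$ with
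$$w\varphi[1,g]=[1,w\pi(\varphi)g],\qquad d(w,1)\le\varepsilon,\qquad d(\varpi(w),1)\le1.$$

Suppose that $\varpi(g)$ is within distance $1$ of $y\in G'$, and that $d(y,y')\le1$. We can choose $\varphi$ with $\varpi(\pi(\varphi)g)=y'$, and then $\varpi(w\pi(\varphi)g)$ is within distance $1$ of $y'$. Start at $p$ and repeat this $n$ times. Using the normality of $\cN_\chi$, we obtain for every $y\in G'$ with $d(y,1)\le n$ a point
$$q_y=[1,g_y]\in z_y\cN_\chi p,\qquad z_y\in Z,\quad d(z_y,1)\le\varepsilon n,\quad d(\varpi(g_y),y)\le1.$$

\emph{Step 4. The contradiction.}

The ball of radius $n$ in $G'$ contains a $3$-separated set with at least $e^{cn}$ points, for large $n$. Fix $\delta'>0$ much smaller than $\min(\delta,1)$. The ball of radius $\varepsilon n$ in $Z$ is covered by $C(\delta')e^{c_1\varepsilon n}$ sets of diameter $\delta'$, and $X$ is covered by finitely many such sets. We may assume $c_1\varepsilon<c$. For large $n$ we then find distinct $y,y'$ in the separated set, and $\gamma\in\Gamma$, with
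$$d(z_yz_{y'}^{-1},1)\le\delta',\qquad d(g_{y'}\gamma,g_y)\le\delta'.$$

The point $z_yz_{y'}^{-1}q_{y'}\gamma$ belongs to $\cN_\chi q_y\gamma$ and is $\delta$-close to $q_y$. By Step 2, $\varpi(\gamma)=1$. Hence $\varpi(g_y)$ and $\varpi(g_{y'})$ are at distance less than $1$, which is impossible since $d(y,y')\ge3$.
\end{proof}

\subsection{The space of orbit closures}

\begin{lemma}\label{le:B}
The space $B_2$ has a $C^1$ structure for which $\beta_2:F_g\to B_2$ is a surjective submersion for every $g$.
\end{lemma}

\begin{proof}
Since $\pi(\cN_\chi)=N_\chi$, the set $Q_g=\beta_1(F_g)$ is the fiber of $B_1\to G/N_\chi$ over $gN_\chi$. We claim that $\beta_1:F_g\to Q_g$ is open. Let $q\in F_g$. A sequence in $Q_g$ converging to $\beta_1(q)$ lifts to a sequence $q_n\to q$ in $M$, with $q_n\in F_{g_n}$ and $gg_n^{-1}\to1$ in $N_\chi$. The map $\pi:\cN_\chi\to N_\chi$ has a continuous local section through $1$, because some product map of the generating subgroups is a submersion at some point. Applying this section moves $q_n$ into $F_g$ without changing $\beta_1(q_n)$ or the limit. This proves the claim.

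By Lemma \ref{le:onto}, the group $\overline\Gamma$ permutes the sets $Q_g$ transitively. Moreover, a point of $B_1$ close to a given point of $Q_g$ is moved into $Q_g$ by an element of $\overline\Gamma$ close to $1$. So $Q_g\to B_2$ is onto and open.

Lemma \ref{le:quot} now gives, for each $g$, $C^1$ structures on $Q_g$ and $B_2$ for which both maps $F_g\to Q_g\to B_2$ are submersions. The group $\cR$ acts transitively on $Q_g$ by $C^1$ diffeomorphisms. An element of $\overline\Gamma$ taking $Q_g$ to $Q_{g'}$ is an $\cR$-equivariant homeomorphism, hence a $C^1$ diffeomorphism by Lemma \ref{le:equiv}. It induces the identity on $B_2$. So the structure on $B_2$ does not depend on $g$.
\end{proof}

We can now finish the proof of Theorem \ref{th:closure}. The elements of $\cH$ and the maps $\hat a$ permute the fibers of $\beta_2$, and they are $C^1$ along the fibers of $M$. By Lemma \ref{le:B} they induce $C^1$ diffeomorphisms of $B_2$. By (F2), the actions of $Z$ and $U^s_a$ on $B_2$ are jointly $C^1$. In particular each $Y\in\fg_\lambda$, $\lambda\in\Phi$, defines a continuous vector field $\overline Y$ on $B_2$. For $q\in F_g$ put
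$$\norm Y_q=\min\{\abs\xi:\ \xi\in T_qF_g,\ D\beta_2(\xi)=\overline Y(\beta_2(q))\}.$$

For $g$ near $g_0$ we can write $gg_0^{-1}=\pi(\sigma_g)$, where $\sigma_g\in U^u_aZU^s_a$ has factors depending continuously on $g$. Then $\beta_2|_{F_g}=\sigma_g\,(\beta_2|_{F_{g_0}})\,\sigma_g^{-1}$, so the surjective maps $D\beta_2|_{T_qF_g}$ depend continuously on $q\in M$. Since $\norm Y_q$ is $\Gamma$-invariant, it follows that $\norm Y_q\le C\abs Y$ on $\Delta$.

Let $q\in\Delta$, choose $a\in\cA$ with $\lambda(a)<0$, and form the maps \eqref{eq:Psi}. The map $\Psi_n$ conjugates the flow of $Y$ to that of $\Ad(b_n)Y$. By \eqref{eq:slow} and \eqref{eq:Ad},
$$\norm Y_q\le Ce^{\varepsilon n}\norm{\Ad(b_n)Y}_{\Psi_nq}\le Ce^{(\lambda(a)+2\varepsilon)n}\abs Y\longrightarrow0.$$
So $\overline Y$ vanishes on $\beta_2(\Delta)$ for all $Y\in\fg_\lambda$. Since $M=Z\Delta$ and $Z$ normalizes $\fg_\lambda$, these fields vanish everywhere. Hence $\cP$ acts trivially on $B_2$. \qed

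\section{Proof of Theorem \ref{th:central}}\label{sec:5}

\subsection{Relations between opposite foliations}
Fix $\chi\in\Phi$ and $q\in M$, and let $S_q$ be the stabilizer of $q$ in $\cP_\chi$. An element of $S_q$ lies in $\cR$, so it commutes with $\cN_\chi$ by Lemma \ref{le:comm}. It therefore fixes the closure of $\cN_\chi q\Gamma$ pointwise. By Theorem \ref{th:closure} this closure contains $\cP_\chi q$. Hence $S_q$ is normal in $\cP_\chi$.

The group $L_q=\cP_\chi/S_q$ injects continuously into $M$, so it is a connected Lie group by (F4). Let $\fl$ be its Lie algebra, and let $\fk\subseteq\fl_0$ be the preimages of $0$ and $\fg_0$ under $D\pi:\fl\to\fg$. The image of $\fl$ lies in the subalgebra $\fu_{-\chi}\oplus\fg_0\oplus\fu_\chi$. Therefore
$$\fl=\fu_{-\chi}\oplus\fl_0\oplus\fu_\chi,\qquad [\fl_0,\fu_{\pm\chi}]\subseteq\fu_{\pm\chi}\oplus\fk.$$

\begin{lemma}\label{le:normalize}
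$[\fl_0,\fu_{\pm\chi}]\subseteq\fu_{\pm\chi}$.
\end{lemma}

\begin{proof}
We treat $\fu_\chi$; the other sign is symmetric. After conjugating by an element of $Z$, we may assume $q\in\Delta$. Let $F$ be the fiber through $q$. The connected subgroup of $L_q$ with Lie algebra $\fk$ has an injective orbit map into $F$. Apply Lemma \ref{le:equiv} to the preimage of this subgroup in $\cP_\chi$. We see that the orbit map is a $C^1$ immersion. Let $\iota:\fk\to T_qF$ be its derivative.

Choose $a\in\cA$ with $\chi(a)<0$, and form the maps \eqref{eq:Psi} for $n\ge0$. By Lemma \ref{le:trans} we have $\Psi_nq=\sigma_nq\gamma_n$, where $\gamma_n\in\Gamma$ and the $\sigma_n$ lie in a bounded set of words. Collecting letters, write $\sigma_n=y_n\varphi_n\rho_n$. Here $y_n\in Z$ is bounded, $\varphi_n\in\cN_\chi$, and $\rho_n$ lies in a bounded set of words in $U_{\pm\chi}$. The map
$$\Lambda_n(q')=\sigma_n^{-1}\Psi_nq'\gamma_n^{-1}$$
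preserves $F$ and fixes $q$. By \eqref{eq:slow}, $\norm{(D_q\Lambda_n)^{\pm1}}\le Ce^{\varepsilon n}$.

Let $\vartheta_n$ be the automorphism of $\cP_\chi$ given by conjugation by $y_n^{-1}\Psi_n$. For $r\in\cR\cap\cP_\chi$, the element $\vartheta_n(r)$ commutes with $\varphi_n$ by Lemma \ref{le:comm}. Hence
$$\Lambda_n(rq)=\rho_n^{-1}\vartheta_n(r)\rho_n\,q.$$
As $S_q$ is normal, this shows that $r\in S_q$ if and only if $\vartheta_n(r)\in S_q$. So $\vartheta_n$ induces automorphisms of $L_q$ and $\fl$, which preserve $\fu_{\pm\chi}$, $\fl_0$ and $\fk$.

The same formula gives $D_q\Lambda_n\,\iota=\iota\Ad(\rho_n^{-1})\vartheta_n$ on $\fk$. The elements $\rho_n$ stay in a compact subset of $L_q$. On $\fu_\chi$ and on $\fl_0/\fk\subseteq\fg_0$, the map $\vartheta_n$ equals $\Ad(y_n^{-1}b_n)$. Altogether,
$$\norm{\vartheta_n^{\pm1}|_{\fk}}\le Ce^{\varepsilon n},\qquad \norm{\vartheta_n|_{\fl_0/\fk}}\le Ce^{\varepsilon n},\qquad \norm{\vartheta_n|_{\fu_\chi}}\le Ce^{-cn}.$$

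Let $\omega(Y,Y')$ be the $\fk$-component of $[Y,Y']$, for $Y\in\fl_0$ and $Y'\in\fu_\chi$. Then
$$\omega(Y,Y')=\vartheta_n^{-1}\omega(\vartheta_nY,\vartheta_nY').$$
For $Y\in\fk$ the right side is $O(e^{(2\varepsilon-c)n})$, so $\omega(Y,Y')=0$. Thus $\omega$ descends to $(\fl_0/\fk)\times\fu_\chi$, and the same estimate now gives $\omega=0$.
\end{proof}

Let $\cR_0$ be the group of elements of $\cR$ which commute with $\cP$. It is normal in $\cH$. For small $u\in U_\chi$ and $v\in U_{-\chi}$ there is a unique relation in $G$ of the form
\begin{equation}\label{eq:rel}
uv=v_1zu_1,\qquad v_1\in U_{-\chi},\quad z\in Z,\quad u_1\in U_\chi,
\end{equation}
with small factors on the right.

\begin{lemma}\label{le:rel}
The relation \eqref{eq:rel} holds in $\cH/\cR_0$.
\end{lemma}

\begin{proof}
Let $\sigma=v_1^{-1}uvu_1^{-1}\in\cP_\chi$, so that $\pi(\sigma)=z$. Shrinking $u$ and $v$ to $1$ joins $\sigma$ to $1$ by a path in $\cP_\chi\cap\pi^{-1}(Z)$. So the image of $\sigma$ in $L_q$ lies in the connected subgroup with Lie algebra $\fl_0$, and it normalizes $U_{\pm\chi}$ by Lemma \ref{le:normalize}.

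Since $\pi$ is injective on $U_{\pm\chi}$, we get $\sigma w\sigma^{-1}q=zwz^{-1}q$ for $w\in U_{\pm\chi}$. This holds for every $q$, so $z^{-1}\sigma$ commutes with $U_{\pm\chi}$. It commutes with $\cN_\chi$ by Lemma \ref{le:comm}. Hence $z^{-1}\sigma\in\cR_0$.
\end{proof}

\subsection{Passing between Weyl chambers}
For regular $t$, every $g\in G$ near $1$ is uniquely a product of small elements of $U^u_t$, $Z$ and $U^s_t$, in this order. Let $s_t(g)$ be the product of the same three elements in $\cH/\cR_0$. It depends only on the chamber of $t$.

Let $t_\pm$ lie in adjacent chambers, with $\pm\chi(t_\pm)>0$, and let $t$ be a point of their common wall which is generic in $\ker\chi$. Then
$$U^u_{t_\pm}=U^u_tU_{\pm\chi},\qquad U^s_{t_\pm}=U_{\mp\chi}U^s_t.$$
The two factorizations of $g$ have the same outer factors, in $U^u_t$ and $U^s_t$. Their middle parts, in $U_\chi ZU_{-\chi}$ and $U_{-\chi}ZU_\chi$, are transformed into each other by one relation \eqref{eq:rel} and by conjugations with elements of $Z$. By Lemma \ref{le:rel}, $s_{t_+}=s_{t_-}$ near $1$. Any two chambers are joined by a sequence of adjacent ones, so all the maps $s_t$ coincide near $1$ with a single map $s$.

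From the definitions, $s(wg)=ws(g)$ for small $g$ and small $w$ in $Z$ or $U^u_t$. Using $s_{-t}$, the same holds for small $w\in U^s_t$. Applying this to the three factors of $g'$ gives $s(g'g)=s(g')s(g)$ for $g',g$ near $1$.

Since $G$ is simply connected, the local homomorphism $s$ extends to a homomorphism $G\to\cH/\cR_0$, and $\pi s=\mathrm{id}$. The image of $s$ contains all small elements of $Z$ and of each $U_\chi$, so $s$ is onto. Therefore $\pi$ is injective on $\cH/\cR_0$, that is, $\cR=\cR_0$. This proves Theorem \ref{th:central} and completes the proof of Theorem \ref{th:main}. \qed

\end{document}
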